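\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{subsec}[equation]{}
\newenvironment{mysubsection}[1]{\begin{subsec}\textbf{#1.}}{\end{subsec}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Zl}{\mathbb Z_{(p)}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\bU}{\mathbf U}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
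\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\holim}{\operatorname{holim}}

\begin{document}

\title[Realization of finite unstable algebras]
{Higher operations and the realization of finite unstable algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 55S10; secondary: 55S20, 55P60, 55P15, 11U05}
\keywords{Unstable algebras, Steenrod's realization problem, higher cohomology
operations, simplicial pro-$p$ groups, decidability}

\begin{abstract}
We prove that it is decidable whether a finite simply connected unstable algebra
is the mod $p$ cohomology of a space, and that cohomology operations of a
computable finite order always settle the question. The realizations are
parametrized by the $p$-adic solutions of explicit polynomial equations.
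Conversely, every system of polynomial equations over $\ZZ$ is encoded by an
algebra of bounded dimension. It follows that the order needed can be almost
exponential in the rank, and that some finite algebras are realized by a space
but by no finite complex.
\end{abstract}

\maketitle
\setcounter{section}{0}

\section*{Introduction}

Steenrod asked in \cite{St} which graded algebras are cohomology algebras of
spaces. Over $\QQ$, all simply connected graded-commutative algebras of finite
type occur (see \cite{QuR}). Over $\Fp$ the algebra must carry an unstable action
of the Steenrod algebra, and Adams' work on the Hopf invariant \cite{Ad} shows
that this is not enough. The answer is known for special classes, such as
polynomial algebras (see \cite{AG}).

For a general unstable algebra $K$ there is an obstruction theory, due to Blanc
\cite{Bl} and developed further in \cite{BRS}; see \cite{BP} for a recent general
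framework. One tries to realize a free resolution of $K$ stage by stage, and
meets higher cohomology operations of increasing order. When $K=H^*Y$, the
resulting operations distinguish the completion of $Y$ from the other
realizations \cite{BS}. Basu, Blanc and Sen showed in \cite{BBS} that they also
describe the differentials and the filtration in the unstable Adams spectral
sequence of $Y$. However, the sequence of obstructions is infinite even when $K$
is finite, so this process does not terminate on a realizable algebra.

We show here that for finite simply connected $K$ one may stop at a computable
order, so that Steenrod's problem is decidable for these algebras. We also
determine how hard it is: in each sufficiently large dimension it is equivalent
to solving polynomial equations over the $p$-adic integers $\Zp$.

\begin{mysubsection}{Realizations of finite order}\label{sorder}
An unstable algebra $K$ over the mod $p$ Steenrod algebra is \emph{simply
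connected} if $K^0=\Fp$ and $K^1=0$. If $K$ is finite, its \emph{dimension} is its
top non-zero degree, and its \emph{rank} is $\dim_{\Fp}K^{>0}$. A
\emph{realization} of $K$ is a space $Y$ with $H^*Y\cong K$ as unstable algebras.
No finiteness condition is imposed on $Y$.

A \emph{realization of order $r$} is a tower of spaces
$$
Y_r\xrightarrow{\,q_{r-1}\,}Y_{r-1}\longrightarrow\dotsb\xrightarrow{\,q_1\,}Y_1
$$
with surjections of unstable algebras $\varepsilon_j:H^*Y_j\to K$, such that
$$
\varepsilon_{j+1}\circ q_j^*=\varepsilon_j\qquad\text{and}\qquad
q_j^*(\Ker\varepsilon_j)=0\qquad(j<r).
$$
A realization gives one of every order, namely the constant tower.

By Lemma \ref{lstd}, we may always take $Y_1$ to be a product of
Eilenberg--Mac~Lane spaces, and $q_j$ to be the principal fibration killing
$\Ker\varepsilon_j$. The classes in $H^*Y_j$ are then cohomology operations of
order $j$, in the sense of universal examples (cf.\ \cite{Ad,Mau}), and
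$\varepsilon_j$ assigns them values in $K$. Thus $K$ has a realization of order
$r$ when the operations of order at most $r$ can be made to act on it
consistently. For example, Adams' factorization of $\operatorname{Sq}^{16}$ shows
that $\mathbb F_2[x]/(x^3)$, with $|x|=16$, has no realization of order $2$. We
always count the order in this way, and make no numerical comparison with the
cosimplicial indexing of \cite{Bl,BBS}.
\end{mysubsection}

\begin{mysubsection}{Main results}
Let $K$ be a finite simply connected unstable algebra. In Sections \ref{cmod} and
\ref{ceq} we describe all of its realizations:

\begin{thma}
From $K$ one can compute polynomials $f_1,\dotsc,f_s\in\ZZ[t_1,\dotsc,t_v]$ and a
subset $T\subseteq(\ZZ/p^2)^v$ such that
$$
Z_K=\{t\in\Zp^v\ :\ f_1(t)=\dotsb=f_s(t)=0,\ \ t\bmod p^2\in T\}
$$
maps onto the set of $p$-types of realizations of $K$. The relation of having the
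same image is defined by a computable first-order formula over $\Zp$.
\end{thma}
\noindent See Theorem \ref{teq}.

In Section \ref{cho} we show that a realization of order $r$ yields a solution of
these equations modulo $p^{r-c}$, where $c$ depends only on $p$ and the dimension
of $K$. From this we obtain our main result:

\begin{thmb}
There is an algorithm which decides whether $K$ is realizable, and whether its
realization is unique up to $p$-type. Moreover, there is a computable function
$\rho$ such that any $K$ of dimension $\leq d$ and rank $\leq N$ which has a
realization of order $\rho(p,d,N)$ is realizable.
\end{thmb}
\noindent See Theorem \ref{tdec}.

In Sections \ref{cconf} and \ref{cuniv} we prove a converse to Theorem A:

\begin{thmc}
There is an integer $d_0$ such that, for each prime $p$, any system $\mathcal E$
of polynomial equations over $\ZZ$ can be converted in polynomial time into a
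finite simply connected unstable algebra $K_{\mathcal E}$ of dimension
$\leq d_0$ with the following properties. It is realizable if and only if
$\mathcal E$ has a solution in $\Zp$. It is realizable by a finite complex if and
only if $\mathcal E$ has a solution in $\Zl$.
\end{thmc}
\noindent See Theorem \ref{tuniv}. This has the following consequences:

\begin{thmd}
Fix $p$ and $d\geq d_0$, and consider finite simply connected unstable algebras of
dimension $\leq d$.
\begin{enumerate}
\item Their realizability is polynomial-time equivalent to the solvability in
$\Zp$ of systems of polynomial equations over $\ZZ$.
\item For each $s\geq2$ there is one of rank $O(s\log s)$ which has a realization
of order $2^s-1$, but is not realizable.
\item There is one which is realized by a space, but by no space of finite type.
\item Hilbert's tenth problem over $\QQ$ reduces to their realizability by finite
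complexes.
\end{enumerate}
\end{thmd}
\noindent See \S\ref{sproofd}. In particular, $\rho$ cannot be chosen
independently of $N$.
\end{mysubsection}

\begin{mysubsection}{Related work}
Over a field of characteristic zero, the homotopy types with given cohomology were
described as a variety modulo a group action by Schlessinger and Stasheff
\cite{SS}. Theorem A is a $p$-adic counterpart, valid at every prime and with
arbitrary torsion. Ekedahl \cite{Ek} used integer-valued polynomials to model
individual homotopy types. Our models are pro-$p$ versions of Kan's free
simplicial groups \cite{Ka}, as in Quillen's treatment \cite{QuP} of Rector's
unstable Adams spectral sequence \cite{Re}. The finiteness comes from the
connectivity theorem of Curtis.

Theorem C is a universality theorem in the spirit of \cite{Mn,Va}, and uses von
Neumann's coordinatization of frames \cite{vN}. Whitehead products were used to
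encode Diophantine equations in extension problems in \cite{CK}. Complete spaces
which are not completions of spaces of finite type go back to \cite{BW}; in
Theorem D(c) the mod $p$ cohomology ring alone forces this behavior.
\end{mysubsection}

\begin{notation}
Spaces are pointed and connected, and (co)homology has coefficients in $\Fp$
unless otherwise indicated. A \emph{$p$-equivalence} is a map inducing an
isomorphism in $H^*$, and two spaces have the same \emph{$p$-type} if they are
joined by a zigzag of these. A space has \emph{finite type} if its integral
homology groups are finitely generated. Linear duals are written $(-)^\vee$.

For a simplicial group $G$, the Moore complex is
$N_nG=\bigcap_{i\geq1}\Ker d_i$, with differential $d_0$. We write $BG$ for the
diagonal of the degreewise nerve, ignoring any topology on $G$. There is a natural
map $S^1\wedge G\to BG$, whose adjoint $G\to\Omega BG$ is a weak equivalence.

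A finite unstable algebra is given by the tables of its product and Steenrod
operations in a homogeneous basis. A polynomial is given by its list of terms,
with coefficients in binary and exponents in unary.
\end{notation}

\section{Background}\label{cback}

We begin with the facts we need about complete spaces and free pro-$p$ groups.

\begin{mysubsection}{Complete spaces}\label{scomp}
The finitely generated $\Zp$-modules form a full subcategory of abelian groups,
closed under kernels, cokernels and extensions. Call a space \emph{complete} if it
is simply connected and its homotopy groups lie in this subcategory. Let $E$ be
complete.
\begin{enumerate}
\item Any $p$-equivalence $Y\to Y'$ induces a weak equivalence
$\map_*(Y',E)\to\map_*(Y,E)$. This follows from the Postnikov tower of $E$, since
a $p$-equivalence induces isomorphisms in $H^*(-;\ZZ/p^k)$ and $H^*(-;\Zp)$.
\item If $Y\to E$ is a map of complete spaces, $n\geq1$, and $H_i(E,Y)=0$ for
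$i\leq n$, then $\pi_i(E,Y)=0$ for $i\leq n$ and
$\pi_{n+1}(E,Y)/p\cong H_{n+1}(E,Y)$. This follows from the relative Hurewicz
theorem and Nakayama's lemma.
\end{enumerate}
\end{mysubsection}

The next lemma is standard, but we include a proof.

\begin{lemma}\label{llim}
Let $(E_j)_{j\geq1}$ be a tower of simply connected spaces whose homotopy groups
are finite $p$-groups, and assume that $\colim_jH^nE_j$ is finite for each $n$.
Then $E=\holim E_j$ is complete, and $\colim_jH^*E_j\cong H^*E$.
\end{lemma}

\begin{proof}
We have $\pi_nE=\lim\pi_nE_j$. Write $\tau_n$ for the $n$-th Postnikov section.
We show by induction that $\tau_nE$ is complete, and that
$\colim H^*\tau_nE_j\cong H^*\tau_nE$ is finite in each degree. The exact sequences
$$
H^nE_j\to\Hom(\pi_nE_j,\Fp)\to H^{n+1}\tau_{n-1}E_j
$$
show that the abelian pro-$p$ group $\pi=\pi_nE$ has only finitely many continuous
homomorphisms to $\Fp$. Hence $\pi$ is a finitely generated $\Zp$-module, and the
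towers $(\pi_nE_j)_j$ and $(\pi/p^k)_k$ are pro-isomorphic. Now
$\colim_kH^*K(\pi/p^k,n)\cong H^*K(\pi,n)$: this is clear for finite $\pi$, and
for $\pi=\Zp$ both sides are $H^*K(\ZZ,n)$. Comparing the Serre spectral sequences
of $\tau_n\to\tau_{n-1}$ completes the induction.
\end{proof}

\begin{lemma}\label{lstd}
Let $K$ be finite and simply connected. Any realization $(Y_j)$ of $K$ of order
$r\leq\infty$ maps to one, $(E_j)$, in which each $E_j$ is simply connected and
has finite $p$-groups as homotopy groups.
\end{lemma}

\begin{proof}
Lifting a homogeneous basis of $K^{>0}$ gives a map $g_1$ from $Y_1$ to a product
$E_1$ of spaces $K(\Fp,n)$. Suppose we have $g_j:Y_j\to E_j$ such that
$\varepsilon'_j=\varepsilon_jg_j^*$ is onto, and bijective in degrees $\leq2$. A
homogeneous basis of $\Ker\varepsilon'_j$ defines a map from $E_j$ to a product of
spaces $K(\Fp,n)$ with $n\geq3$, finitely many for each $n$. Let $E_{j+1}$ be its
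homotopy fiber. Since $q_j^*$ kills $\Ker\varepsilon_j$, the map $g_jq_j$ lifts to
$g_{j+1}:Y_{j+1}\to E_{j+1}$. The transgression from degree $2$ is injective, so
$H^2E_{j+1}=H^2E_j$, and the induction continues.
\end{proof}

Applying both lemmas to a constant tower, we see that any space with finite simply
connected cohomology has a $p$-equivalence to a complete space, its
\emph{completion}. By \S\ref{scomp}(a), two such spaces have the same $p$-type
exactly when their completions are weakly equivalent.

\begin{mysubsection}{Free pro-$p$ groups}\label{sfree}
For a pro-$p$ group $F$, the lower central series and the lower $p$-central series
are the closed subgroups
$$
\Gamma_1=P_1=F,\qquad\Gamma_{k+1}=[\Gamma_k,F],\qquad P_{k+1}=P_k^p\,[P_k,F].
$$
We have $[P_k,P_l]\subseteq P_{k+l}$. Let $F=F(S)$ be the free pro-$p$ group on a
finite set $S$. We use the following classical facts (see \cite{La,DD}):
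\begin{enumerate}
\item Elements of $F$ form a basis if and only if their images form a basis of the
vector space $F/P_2$.
\item $\Gamma_k/\Gamma_{k+1}$ is naturally the $k$-th Lie power
$\Lie^k(F/\Gamma_2)$ over $\Zp$. Each element of $F/\Gamma_{c+1}$ is uniquely an
ordered product $\prod_ww^{t_w}$, where $t_w\in\Zp$ and $w$ runs over the basic
commutators of weight $\leq c$.
\item The Magnus map $\mu:F\to\Zp\langle\langle S\rangle\rangle$, $s\mapsto1+s$,
identifies the completed group ring of $F$ with the ring of non-commutative power
series. An element $g$ lies in $\Gamma_{c+1}$ if and only if $\mu(g)-1$ involves
only words of length $>c$. Moreover, $\mu(P_k)\subseteq1+(p,S)^k$.
\end{enumerate}
\end{mysubsection}

We shall also need two deeper results.

\begin{thm}[Curtis \cite{Cu1,Cu2}]\label{tcurtis}
If $A$ is a degreewise free simplicial abelian group with $A_0=0$, then
$\pi_i\Lie^k(A)=0$ whenever $k>2^i$.
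\end{thm}

\begin{thm}[Ax--Kochen, Ershov; see \cite{AK,Co}]\label{take}
There is an algorithm which, given $p$ and a first-order sentence in the language
of rings, decides whether the sentence holds in $\Zp$.
\end{thm}

\section{CW models for complete spaces}\label{cmod}

From now until the end of Section \ref{cho} we fix $d\geq2$ and set
$c=\max(2^d,p)$. Our aim in this section is to replace complete spaces with
cohomology in degrees $\leq d$ by simplicial groups of nilpotency class $\leq c$.

\begin{defn}\label{dmodel}
Let $X=(X_1,\dotsc,X_{d-1})$ be a list of finite sets. Let $S_n$ be the set of
symbols $\sigma^*x$, where $x\in X_k$ and $\sigma:[n]\to[k]$ is an
order-preserving surjection. A \emph{model} with basis $X$ is a simplicial pro-$p$
group $G$ with $G_n=F(S_n)$, in which the degeneracies act on the symbols in the
evident way, and
$$
d_ix=1\quad(i\geq1),\qquad a_x:=d_0x\in P_2\qquad\text{for all }x\in X_n.
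$$
Replacing $F(S_n)$ by $F(S_n)/P_r$ (with $r\geq2$) or by $F(S_n)/\Gamma_{c+1}$, we
obtain the notions of a \emph{$P_r$-model} and a \emph{$\Gamma_{c+1}$-model}. We
write $G^{(n)}$ for the submodel with basis $X_1,\dotsc,X_n$.
\end{defn}

Note that $G_0=1$, and that $N_*(G/P_2)$ has basis $X$ and zero differential.

By the simplicial identities, a face of $\sigma^*x$ is another symbol, or $1$, or a
degeneracy of $a_x$. Thus any family of elements $a_x\in P_2F(S_{n-1})$
($x\in X_n$) determines homomorphisms $d_i$. These define a model if and only if
\begin{equation}\label{eqcycle}
d_ia_x=1\qquad(x\in X_n,\ n\geq2,\ 0\leq i\leq n-1).
\end{equation}
Necessity follows from $d_id_0=d_0d_{i+1}$. Conversely, given $G^{(n-1)}$,
condition \eqref{eqcycle} says that $a_x$ is a pointed map
$S^{n-1}=\Delta^{n-1}/\partial\Delta^{n-1}\to G^{(n-1)}$. Then $G^{(n)}$ is the
pushout obtained by freely extending each $a_x$ over $D^n=\Delta^n/\Lambda^n_0$.
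The same holds for $P_r$-models and $\Gamma_{c+1}$-models.

\begin{mysubsection}{Polynomial cochains}\label{spoly}
Let $G$ be a model, so that $(BG)_n=(G_n)^n$. The completed group algebra of
$(G_n)^n$ over $\Fp$ is $\Fp\langle\langle S_n\rangle\rangle^{\widehat\otimes n}$,
and the powers of its augmentation ideal $\mathfrak a$ give the filtration by total
word length. Let $A_k^n$ be the space of continuous functions $(G_n)^n\to\Fp$ whose
linear extension vanishes on $\mathfrak a^{k+1}$. The structure maps of $BG$ and
the diagonal preserve the filtration. So $A_k$ is a cosimplicial vector space,
$A_k\cdot A_l\subseteq A_{k+l}$ under pointwise multiplication, and $\bigcup_kA_k$
consists of all continuous cochains.

The quotient $A_k/A_{k-1}$ is dual to the diagonal of the weight $k$ part of the
bar construction on the tensor algebra of $G/P_2$. The bar construction on a
tensor algebra has homology only in weights $0$ and $1$, where it is $\Fp$ and the
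suspension of the generators. Therefore $A_1\to A_k$ is a quasi-isomorphism for
all $k\geq1$, $H^0A_1=\Fp$, and naturally
\begin{equation}\label{eqcoh}
H^{n+1}A_1\cong N_n(G/P_2)^\vee\qquad(n\geq0).
\end{equation}

The cup product of two cocycles in $A_1$ lies in $A_2$. The Bockstein and the
reduced powers (or squares) of a cocycle $u$ are represented by universal linear
combinations of products $\theta_1^*u\dotsm\theta_p^*u$, where the $\theta_i$ are
simplicial operators. These formulas come from acyclic models, and can be computed
(see \cite[\S\S7--8]{May}; for odd $p$ the Bockstein is the operation $\beta P^0$
there). For $u\in A_1$ they take values in $A_p$. Write $K(G)$ for $H^*A_1$, with
the product and operations obtained from $H^*A_1\cong H^*A_p$.

The spaces $A_1\subseteq\dotsb\subseteq A_p$ involve only the group algebras modulo
$\mathfrak a^{p+1}$. By \S\ref{sfree}(c), these are unchanged if $F(S_n)$ is
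replaced by $F(S_n)/P_r$ with $r>p$. Hence $K(G)$ is also defined for such
$P_r$-models. It is natural for simplicial homomorphisms, it satisfies
\eqref{eqcoh}, and $K(G)=K(G/P_r)$ for any model $G$.
\end{mysubsection}

\begin{lemma}\label{lcells}
Let $G$ be a model.
\begin{enumerate}
\item $BG$ is complete, and $H^*BG\cong K(G)$ naturally.
\item The maps $x:D^n\to G^{(n)}$ induce a $p$-equivalence
$$
BG^{(n-1)}\cup\bigcup_{x\in X_n}S^1\wedge D^n\longrightarrow BG^{(n)},
$$
where the cell of $x$ is attached along
$[a_x]\in\pi_{n-1}G^{(n-1)}=\pi_nBG^{(n-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $BG\simeq\holim_kB(G/P_k)$, and the colimit of the cochains on the spaces
$B(G/P_k)$ is $\bigcup_kA_k$. So (a) follows from Lemma \ref{llim} and
\S\ref{spoly}.

By (a) and \eqref{eqcoh}, $H_*(BG^{(n)},BG^{(n-1)})$ is concentrated in degree
$n+1$, where it has dimension $|X_n|$. Dividing $G^{(n)}/P_2$ by the image of
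$G^{(n-1)}$ gives a map of pairs to $(K(\Fp X_n,n+1),*)$. This takes the new cells
to a basis of $\pi_{n+1}$, so they form a basis of the relative homology.
\end{proof}

\begin{prop}\label{pmodel}
Let $E$ be a complete space.
\begin{enumerate}
\item There are a model $G$ and a $d$-connected map $u:BG\to E$ which induces an
isomorphism in $H_i$ for $i\leq d$.
\item Given any $d$-connected map $u:BG\to E$ with $G$ a model, another model $G'$,
and a map $f:BG'\to E$, there is a continuous simplicial homomorphism
$\varphi:G'\to G$ with $u\circ B\varphi\simeq f$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose we have $Y=BG^{(n-1)}\to E$, inducing isomorphisms in $H_i$ for
$i\leq n$; for $n=1$ we take $Y=*$. Since $H_{n+1}Y=0$, \S\ref{scomp}(b) shows that
the map is $n$-connected, and that
$$
\pi_{n+1}(E,Y)/p\cong H_{n+1}(E,Y)\cong H_{n+1}E.
$$
If $n=d$ we are done. Otherwise, lift a basis $X_n$ of this group to
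$\pi_{n+1}(E,Y)$, and represent the boundaries of the lifts by Moore cycles
$a_x\in G^{(n-1)}_{n-1}$.

These boundaries have zero image in $H_nY$. The space $B(G^{(n-1)}/P_2)$ is a
product of spaces $K(\Fp,i)$, so its Hurewicz map is injective, and $a_x$ has zero
class in $\pi_{n-1}(G^{(n-1)}/P_2)$. As the Moore differential vanishes there,
$a_x\in P_2$. We thus obtain a model $G^{(n)}$. The chosen lifts extend $Y\to E$
over the new cells, and then over $BG^{(n)}$, by Lemma \ref{lcells}(b) and
\S\ref{scomp}(a). The extension induces isomorphisms in $H_i$ for $i\leq n+1$.

(b) Suppose $\varphi$ is defined on $G'^{(n-1)}$, where $n\leq d-1$, and deform $f$
so that it equals $u\circ B\varphi$ on $BG'^{(n-1)}$. For each basis element $x$ of
dimension $n$, $f$ gives a map $D^n\to\Omega E$ whose restriction to $S^{n-1}$ is
lifted by $\varphi(a_x):S^{n-1}\to G$. Since $G$ is a Kan complex and
$G\to\Omega E$ is $(d-1)$-connected, this lift extends to a map $D^n\to G$ which
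lifts the given one up to homotopy relative to $S^{n-1}$. Take this as
$\varphi(x)$. Then $u\circ B\varphi\simeq f$ on the source of the map in Lemma
\ref{lcells}(b), and so on $BG'^{(n)}$, by \S\ref{scomp}(a).
\end{proof}

\begin{thm}\label{tclass}
\
\begin{enumerate}
\item Any space whose cohomology is finite, simply connected, and of dimension
$\leq d$ has the $p$-type of $BG$ for some model $G$.
\item Any $\Gamma_{c+1}$-model is of the form $G/\Gamma_{c+1}$ for a model $G$ with
the same basis.
\item For models $G$ and $G'$, the spaces $BG$ and $BG'$ have the same $p$-type if
and only if $G/\Gamma_{c+1}\cong G'/\Gamma_{c+1}$.
\end{enumerate}
\end{thm}

\begin{proof}
For (a), apply Proposition \ref{pmodel}(a) to the completion.

Let $G$ be any model. The Moore complex of $G/\Gamma_2$ is a finite complex of free
$\Zp$-modules, hence a sum of complexes of the forms $\Zp$ and
$p^e:\Zp\to\Zp$. Thus $G/\Gamma_2\cong\Zp\otimes A$, with $A$ as in Theorem
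\ref{tcurtis}, and $\Gamma_k/\Gamma_{k+1}\cong\Zp\otimes\Lie^k(A)$ is $d$-connected
for all $k>c$. It follows that
$\Gamma_{c+1}=\lim_k\Gamma_{c+1}/\Gamma_k$ is $(d-1)$-connected. So the fibration
$G\to G/\Gamma_{c+1}$ has the right lifting property with respect to
$\partial\Delta^n\to\Delta^n$ for $n\leq d$.

To prove (b), suppose $G^{(n-1)}$ has been constructed. By the lifting property,
each attaching map $S^{n-1}\to G^{(n-1)}/\Gamma_{c+1}$ lifts to $G^{(n-1)}$. The
lifts lie in $P_2$, since $\Gamma_{c+1}\subseteq P_2$, and so they define
$G^{(n)}$.

For (c), a weak equivalence $BG'\to BG$ is homotopic to some $B\varphi$, by
Proposition \ref{pmodel}(b). By \eqref{eqcoh}, $\varphi$ is an isomorphism modulo
$P_2$, so it is an isomorphism by \S\ref{sfree}(a). Conversely, the lifting
property lets us lift an isomorphism $G'/\Gamma_{c+1}\to G/\Gamma_{c+1}$, one basis
element at a time, to a homomorphism $G'\to G$. This is again an isomorphism by
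\S\ref{sfree}(a).
\end{proof}

\section{The equations of an unstable algebra}\label{ceq}

Let $K$ be a finite simply connected unstable algebra of dimension $\leq d$ and
rank $N$. Choose sets $X_n$ with $|X_n|=\dim K^{n+1}$.

\begin{mysubsection}{The polynomials}\label{spol}
For each $x\in X_n$, and each basic commutator $w$ of weight $\leq c$ on $S_{n-1}$,
introduce an unknown $t_{x,w}$. Let $v$ be the number of unknowns. A point
$t\in\Zp^v$ determines elements
$$
a_x(t)=\prod_ww^{t_{x,w}}\in F(S_{n-1})/\Gamma_{c+1},
$$
and every family of such elements arises from a unique $t$. Modulo words of length
$>c$ we have
\begin{equation}\label{eqmagnus}
\mu(a_x(t))=\prod_w\ \sum_{i=0}^c\binom{t_{x,w}}{i}(\mu(w)-1)^i.
\end{equation}
The coefficient of a word of length $l$ in \eqref{eqmagnus} is a polynomial in $t$,
over $\QQ$, of degree $\leq l$. We obtain $\mu(d_ia_x(t))$ by substituting
$\mu(d_is)-1$ for each letter $s$, and $\mu(d_is)$ is $1$, or $1$ plus a letter, or
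a series \eqref{eqmagnus} with its letters renamed. So the coefficients of
$\mu(d_ia_x(t))-1$ are computable polynomials of degree $\leq2c$. Multiply them by
positive integers to clear denominators, and call the results $f_1,\dotsc,f_s$. By
\S\ref{sfree}(c), they all vanish at $t$ if and only if the $a_x(t)$ satisfy
\eqref{eqcycle}.
\end{mysubsection}

\begin{mysubsection}{The residue condition}\label{sres}
Reduce the series \eqref{eqmagnus} modulo $p$ and modulo words of length $>p$. Only
binomial coefficients with $i\leq p$ remain, so the result depends only on
$t\bmod p^2$. Its linear terms vanish if and only if each $a_x(t)$ lies in $P_2$.

For a model, or a $P_r$-model with $r>p$, these reduced series determine the
cosimplicial operators on $A_p$. We can then compute $K(G)$ as follows. Choose
cocycles in $A_1$ representing a basis, evaluate the universal formulas of
\S\ref{spoly} in degrees $\leq d$, and solve linear equations to write each value
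as a cocycle of $A_1$ plus a coboundary in $A_p$.

This computation can be attempted for any residue class in $(\ZZ/p^2)^v$. Let $T$
be the set of classes for which the linear terms vanish, the computation succeeds,
and the resulting tables agree with those of $K$ after a change of homogeneous
basis. Clearly $T$ is computable.
\end{mysubsection}

\begin{thm}\label{teq}
Let $Z_K$ be the set of $t\in\Zp^v$ with $f_1(t)=\dotsb=f_s(t)=0$ and
$t\bmod p^2\in T$. There is a surjection from $Z_K$ to the set of $p$-types of
realizations of $K$, and the relation of having the same image is defined by a
computable first-order formula.

For fixed $p$ and $d$, the $f_i$ can be computed in time polynomial in $N$, and
membership in $T$ can be verified in polynomial time, given the change of basis.
\end{thm}

\begin{proof}
A point $t\in Z_K$ defines a $\Gamma_{c+1}$-model. By Theorem \ref{tclass}, this
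lifts to a model $G$, and the $p$-type of $BG$ depends only on $t$. Since
$c\geq p$, the reduced series of $G$ are those of $t$, so $H^*BG\cong K(G)\cong K$.
Conversely, any realization has the $p$-type of some $BG$. By \eqref{eqcoh} we may
take $X$ as the basis of $G$, and then the coordinates of $G/\Gamma_{c+1}$ lie in
$Z_K$.

A homomorphism $\varphi$ from the $\Gamma_{c+1}$-model of $t$ to that of $t'$ is a
family of elements $y_x=\varphi(x)$ with $d_iy_x=1$ for $i\geq1$ and
$d_0y_x=\varphi(a_x(t))$. As in \S\ref{spol}, these are polynomial equations in
$t$, $t'$ and the coordinates of the $y_x$. By \S\ref{sfree}(a), $\varphi$ is an
isomorphism exactly when, for each $n$, the exponents of the elements of $X_n$ in
the $y_x$ ($x\in X_n$) form an invertible matrix. By Theorem \ref{tclass}(c), this
gives the required formula.

Finally, $|S_n|\leq2^nN$. For fixed $p$ and $d$, it follows that $v$, $s$, and the
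dimensions of the $A_p^n$ ($n\leq d+1$) are polynomially bounded in $N$, while the
$f_i$ have bounded degree.
\end{proof}

\section{Higher operations and approximate solutions}\label{cho}

We now relate the order of a realization to $p$-adic precision. The models of the
spaces in a tower have more generators than $K$ allows. We shall see that each
step down the tower pushes the superfluous ones one step further into the lower
$p$-central series.

\begin{lemma}\label{lpush}
If $L$ is a closed subgroup of a pro-$p$ group $F$, then for all $k\geq1$
$$
P_k(L\cdot P_2F)\subseteq P_kL\cdot P_{k+1}F.
$$
\end{lemma}

\begin{proof}
This is clear for $k=1$. Let $l\in P_kL$, $g\in P_{k+1}F$, $l'\in L$ and
$g'\in P_2F$. Modulo $P_{k+2}F$, the element $g$ is central, $g^p=1$, and $g'$
commutes with $P_kF$. Hence $(lg)^p\equiv l^p$ and $[lg,l'g']\equiv[l,l']$, which
gives the inductive step.
\end{proof}

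\begin{prop}\label{papprox}
If $K$ has a realization of order $r>c$, there is a $t\in\Zp^v$ with
$t\bmod p^2\in T$ and $f_i(t)\equiv0\pmod{p^{r-c}}$ for all $i$.
\end{prop}

\begin{proof}
By Lemma \ref{lstd}, we may assume that the tower $(E_j)$ consists of complete
spaces. Proposition \ref{pmodel} provides models $G[j]$, maps $BG[j]\to E_j$
inducing isomorphisms in homology through degree $d$, and homomorphisms
$\varphi_j:G[j+1]\to G[j]$ covering the maps $q_j$ up to homotopy.

Through \eqref{eqcoh}, the dual of $\varepsilon_j$ identifies $(K^{>0})^\vee$ with
a graded subspace $C_j$ of $N_*(G[j]/P_2)$. The two conditions of \S\ref{sorder}
say that $\varphi_j$ maps $C_{j+1}$ isomorphically onto $C_j$, and maps all of
$N_*(G[j+1]/P_2)$ into $C_j$.

Lift a basis of $C_r$ to the Moore complex of $G[r]$, using products of basis
elements, and identify the lifts with $X$. Let $L[j]_n\subseteq G[j]_n$ be the
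closed subgroup generated by the images of the degeneracies $\sigma^*x\in S_n$. By
the Dold--Kan correspondence, these images are linearly independent modulo $P_2$,
and span the simplicial subspace of $G[j]/P_2$ with Moore complex $C_j$. Hence
$L[j]_n$ is free on $S_n$ and is a retract of $G[j]_n$, by \S\ref{sfree}(a).
Moreover, in each simplicial dimension,
$$
\varphi_j(L[j+1])=L[j]\qquad\text{and}\qquad
\varphi_j(G[j+1])\subseteq L[j]\cdot P_2G[j].
$$
By Lemma \ref{lpush}, $\varphi_j$ therefore maps $L[j+1]\cdot P_kG[j+1]$ into
$L[j]\cdot P_{k+1}G[j]$. After $r-1$ steps, we find that the image of $G[r]$ in
$G[1]$ lies in $L[1]\cdot P_rG[1]$.

Let $\overline G$ be the image of $G[r]$ in $G[1]/P_r$. This is a simplicial group,
and we have just shown that $\overline G_n$ is the image of $L[1]_n$. As the latter
is a retract, $L[1]_n\cap P_kG[1]_n=P_kL[1]_n$ for all $k$. Taking $k=r$ gives
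$\overline G_n=F(S_n)/P_r$, and taking $k=2$ gives $d_0x\in P_2\overline G$. The
other faces of $x$ are trivial, so $\overline G$ is a $P_r$-model with basis $X$.

The composite $H^*E_1\to K(G[1])\to K(\overline G)$ preserves products and Steenrod
operations. In degrees $1,\dotsc,d$ it is dual to the inclusion of $C_1$. It is
therefore onto, with kernel $\Ker\varepsilon_1$, and so $K(\overline G)\cong K$.

Lift the attaching elements of $\overline G$ to $a_x\in F(S_{n-1})$, and let $t$ be
their coordinates modulo $\Gamma_{c+1}$. Since $r>c\geq p$, the reduced series of
$t$ are those of $\overline G$, so $t\bmod p^2\in T$. Finally, $d_ia_x\in P_r$. By
\S\ref{sfree}(c), the coefficient in $\mu(d_ia_x)-1$ of any word of length $\leq c$
is divisible by $p^{r-c}$.
\end{proof}

\begin{thm}\label{tdec}
There is an algorithm which, given $p$, a finite simply connected unstable algebra
$K$, and $k\geq1$, decides whether $K$ has realizations of at least $k$ distinct
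$p$-types. There is a computable function $\rho$ such that any such $K$ of
dimension $\leq d$ and rank $\leq N$ with a realization of order $\rho(p,d,N)$ is
realizable.
\end{thm}

\begin{proof}
By Theorem \ref{teq}, the existence of $k$ distinct $p$-types is expressed by a
computable first-order sentence about $\Zp$. Now apply Theorem \ref{take}.

Suppose $K$ is not realizable, so that $Z_K$ is empty. Since $\Zp^v$ is compact,
there is an $m\geq2$ for which the congruences $f_i(t)\equiv0\pmod{p^m}$ have no
solution with residue in $T$, and we can find it by search. By Proposition
\ref{papprox}, $K$ has no realization of order $m+c$, and so none of any higher
order. There are finitely many $K$ of dimension $\leq d$ and rank $\leq N$, and we
can list those which are not realizable. Let $\rho(p,d,N)$ be the largest of the
resulting numbers $m+c$, or $1$ if there are none.
\end{proof}

A finite graded $\Fp$-algebra carries only finitely many unstable actions of the
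Steenrod algebra. So it is also decidable whether a finite simply connected graded
$\Fp$-algebra is the cohomology \emph{ring} of a space.

\section{Realizing configurations of linear maps}\label{cconf}

For the converse, we first construct algebras whose realizability is a lifting
problem in linear algebra.

\begin{defn}
A \emph{pattern} consists of finite sets $I$ and $J$ and a relation $i\sim j$
between them. A \emph{configuration} with this pattern over a commutative ring $R$
consists of maps of finitely generated free $R$-modules
$$
\alpha_i:U_i\to V\quad(i\in I),\qquad\beta_j:V\to W_j\quad(j\in J),
$$
such that $\beta_j\alpha_i=0$ whenever $i\sim j$. Given $R\to\Fp$, a configuration
over $\Fp$ \emph{lifts to $R$} if it is the reduction of one over $R$.
\end{defn}

\begin{mysubsection}{The algebra of a configuration}\label{salg}
Give symbols $x_i$ and $y_j$ distinct degrees of the form $2\cdot3^k$. Let $D$ be
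the largest of these, and set $\ell=4D$. Let
$$
Q=\Fp[x_i,y_j]\big/\big(x_ix_{i'},\ y_jy_{j'},\ \text{and }x_iy_j\text{ for }
i\sim j\big),
$$
where the relations include all squares. For a configuration $\cC$ over $\Fp$,
consider the graded vector space
$$
\bigoplus_iU_i\ \oplus\ V\ \oplus\ \bigoplus_{i\not\sim j}U_{ij}\ \oplus\
\bigoplus_jW_j,
$$
where $U_{ij}$ is a copy of $U_i$. The summands are placed in degrees $\ell-|x_i|$,
$\ell$, $\ell-|x_i|+|y_j|$, and $\ell+|y_j|$, respectively. Let $x_i$ act by
$\alpha_i:U_i\to V$ and $\beta_j\alpha_i:U_{ij}\to W_j$. Let $y_j$ act by
$\beta_j:V\to W_j$ and the identity $U_i\to U_{ij}$. All other actions are zero.
Then $x_iy_j$ and $y_jx_i$ both act by $\beta_j\alpha_i$ on $U_i$, and by zero on
the other summands, so we have a $Q$-module.

Let $K_\cC$ be the square-zero extension of $Q$ by this module. It is evenly
graded, and homogeneous elements of positive degree have square zero. It is thus an
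unstable algebra, with all Steenrod operations of positive degree acting trivially.
Its dimension is at most $5D$, which depends only on the pattern. The monomials of
$Q$ and the summands listed above lie in distinct degrees, and $K_\cC$ vanishes in
degree $|x_i|+|y_j|$ when $i\sim j$.
\end{mysubsection}

\begin{mysubsection}{The space of a lift}\label{sspace}
Let $(\alpha_i,\beta_j)$ be a configuration over $R=\ZZ$ or $\Zp$. We construct a
space $Y$ in three steps. When $R=\Zp$, we replace the wedges $\bU_i$ below, and
the result of each step, by their completions. In either case the homotopy groups
which occur are $R$-modules, and all additive maps between them are $R$-linear.

\emph{Step 1.} Let $\bU_i$ be a wedge of spheres of dimension $\ell-|x_i|$, with
bottom homotopy group $U_i^\vee$. Let $Y'$ be the union of the wedge of all the
$S^{|x_i|}$, $S^{|y_j|}$ and $\bU_i$ with the products
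$$
S^{|x_i|}\times S^{|y_j|}\quad\text{and}\quad\bU_i\times S^{|y_j|}\qquad
(i\not\sim j).
$$

\emph{Step 2.} Write $\iota_i$ for the class of $S^{|x_i|}$, and use Whitehead
products to define
$$
\omega:V^\vee\to\pi_{\ell-1}Y',\qquad
\omega(\lambda)=\sum_i[\iota_i,\lambda\alpha_i].
$$
Form $Y''$ by attaching $\ell$-cells along the images of a basis. By linearity,
each $\lambda\in V^\vee$ then gives a class in $\pi_\ell(Y'',Y')$ with boundary
$\omega(\lambda)$.

For $I'\subseteq I$, let
$C^\circ(I')=\bigvee_{i\in I'}(S^{|x_i|}\vee S^{\ell-|x_i|})$. Form $C(I')$ by
attaching an $\ell$-cell along the sum of the Whitehead products of these pairs of
spheres. Its reduced cohomology has a basis $x_i,u_i,z$, whose only non-zero
products are $x_iu_i=z$, and its suspension is a wedge of spheres. If
$\lambda\alpha_i=0$ for all $i\notin I'$, the relative class of $\lambda$ defines
a map
$$
g_\lambda:C(I')\to Y'',
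$$
which is the inclusion on $S^{|x_i|}$, and maps $S^{\ell-|x_i|}$ to $\bU_i$ by
$\lambda\alpha_i$.

\emph{Step 3.} Let $I_j=\{i:i\not\sim j\}$. For each element $\kappa$ of a basis of
$W_j^\vee$, the relations $\beta_j\alpha_i=0$ provide a map
$g_{\kappa\beta_j}:C(I_j)\to Y''$. The products in Step 1 extend it to
$$
(C(I_j)\times*)\ \cup\ (C^\circ(I_j)\times S^{|y_j|}),
$$
which is the complement of the top cell of $C(I_j)\times S^{|y_j|}$. We obtain $Y$
by gluing in this top cell, for every $j$ and $\kappa$.
\end{mysubsection}

\begin{lemma}\label{lspace}
$H^*Y\cong K_\cC$ as unstable algebras, where $\cC$ is the reduction of
$(\alpha_i,\beta_j)$ modulo $p$.
\end{lemma}

\begin{proof}
All cells have even dimension, and they identify $H^*Y$ with $K_\cC$ additively.
Consider the maps to $Y$ from $Y'$, from $C(I)$ (by the $g_\lambda$), and from the
products $C(I_j)\times S^{|y_j|}$ of Step 3. Together they are injective in
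cohomology. Their sources have trivial Steenrod operations, hence so does $Y$. It
remains to check that each of them induces a ring homomorphism on $K_\cC$.

For $Y'$ we get the quotient by the ideal $V\oplus\bigoplus_jW_j$. The map
$g_\lambda^*$ is given by
$$
x_i\mapsto x_i,\qquad U_i\ni e\mapsto\lambda(\alpha_ie)\,u_i,\qquad
V\ni e\mapsto\lambda(e)\,z.
$$
The map associated to $\kappa$ is given by the same formulas, with
$\lambda=\kappa\beta_j$ and $i\in I_j$, together with
$$
y_j\mapsto y_j,\quad x_iy_j\mapsto x_iy_j,\quad
U_{ij}\ni e\mapsto\lambda(\alpha_ie)\,u_iy_j,\quad
W_j\ni e\mapsto\kappa(e)\,zy_j.
$$
In both cases the remaining summands of positive degree map to zero. Comparison
with \S\ref{salg} shows that these are ring homomorphisms; in the second case we
use that $\lambda\alpha_i=0$ for $i\notin I_j$.
\end{proof}

\begin{prop}\label{pconf}
Let $\cC$ be a configuration over $\Fp$.
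\begin{enumerate}
\item $K_\cC$ is realizable if and only if $\cC$ lifts to $\Zp$.
\item If $K_\cC$ is realized by a space of finite type, then $\cC$ lifts to $\Zl$.
If $\cC$ lifts to $\Zl$, then $K_\cC$ is realized by a simply connected finite
complex.
\item If $\cC$ lifts to $\ZZ/p^m$, with $m\geq2$, then $K_\cC$ has a realization of
order $m-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $H^*Y\cong K_\cC$ as rings. Since $K_\cC$ is evenly graded, the Bockstein
sequences show that $H^*(Y;\ZZ/p^k)$ is free over $\ZZ/p^k$, and that the reduction
maps are onto. Their limit is thus a free $\Zp$-module with a graded ring structure
reducing to $K_\cC$. Lift $x_i$ and $y_j$ to this ring. For $i\sim j$ the product
of the lifts lies in a zero group, so multiplication by them gives a lift of $\cC$.
If $Y$ has finite type, the same argument applies to $H^*(Y;\Zl)$.

The other implication in (a) is Lemma \ref{lspace}. Given a lift to $\Zl$, we may
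multiply all its matrices by an integer congruent to $1$ modulo $p$ to get a lift
to $\ZZ$, and then $Y$ is a finite complex. This proves (b).

For (c), choose integer matrices $\alpha_i$ and $\beta_j$ lifting $\cC$, with
$\beta_j\alpha_i=p^m\gamma_{ji}$ for $i\sim j$. Set $\gamma_{ji}=0$ for
$i\not\sim j$, and let $\gamma_i:U_i\to W=\bigoplus_jW_j$ have components
$\gamma_{ji}$. For $1\leq h\leq m-1$, the maps
$$
(\alpha_i,\ p^h\gamma_i):U_i\to V\oplus W,\qquad
(\beta_j,\ -p^{m-h}\mathrm{pr}_j):V\oplus W\to W_j
$$
form a configuration over $\ZZ$. Let $Y_h$ be its space. By Lemma \ref{lspace},
$H^*Y_h=K_\cC\oplus W/p$, where the extra summand lies in degree $\ell$ and is an
ideal. Let $\varepsilon_h$ be the projection onto $K_\cC$.

The endomorphism $1\oplus p$ of $V\oplus W$, together with the identity on each
$U_i$ and $W_j$, maps the $h$-th configuration to the $(h+1)$-st. Its dual is
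therefore compatible with $\omega$, and is realized by a map $Y''_{h+1}\to Y''_h$
which is the identity on $Y'$. Choose the maps $g_{\kappa\beta_j}$ of Step 3 for
$h=m-1$, and use their composites with these maps for smaller $h$. We then get
extensions $q_h:Y_{h+1}\to Y_h$, and $q_h^*$ is the identity on $K_\cC$ and zero on
$W/p$, as required.
\end{proof}

\section{Universality of the realization problem}\label{cuniv}

It remains to encode polynomial equations by configurations. To bound the
dimension we need a single pattern for all systems, and we obtain it from a single
finitely presented ring.

In this section $R$ is a commutative local ring with maximal ideal $\mathfrak m$
and residue field $\Fp$. If $\Lambda$ is a ring and $M$ is a finite
$\Lambda/p$-module, we say that $M$ \emph{lifts to $R$} if it is the reduction of a
$\Lambda\otimes R$-module which is finitely generated and free over $R$.

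\begin{lemma}\label{lframe}
For each finitely presented ring $\Lambda$ there is a pattern with the following
property. Any finite $\Lambda/p$-module $M$ determines a configuration $\cC(M)$,
with $V=M^3$ and $U_i=W_j=M$, which lifts to $R$ if and only if $M$ does.
\end{lemma}

\begin{proof}
By naming subexpressions, we can present $\Lambda$ by a finite set of generators,
including $0$ and $1$, and relations of the form $g+hg'=h'$. With $g$ and $h$
ranging over the generators, let $I$ consist of the columns
$$
b(g,h)=(1,g,h)^{\mathsf T},\qquad b'(h)=(0,1,h)^{\mathsf T},\qquad
e_3=(0,0,1)^{\mathsf T},
$$
and let $J$ consist of the rows
$$
(1,0,0),\qquad r(g)=(g,-1,0),\qquad s(g,h)=(g,h,-1).
$$
Write $e_1=b(0,0)$ and $e_2=b'(0)$. A column and a row are related if their product
is zero in $\Lambda$. Letting them act on $M$ defines $\cC(M)$, and a lift of $M$
gives a lift of $\cC(M)$.

Conversely, suppose $\cC(M)$ is lifted, and denote the lifted maps by the same
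symbols. The maps $e_1,e_2,e_3$ split $V$ into three summands. The three components
of $b(1,1)$ are isomorphisms, and we use them to identify all three summands with
one module $\widetilde M$ lifting $M$. We may compose any column or row with an
isomorphism of its source or target. We can thus arrange that the first entry of
$b(g,h)$ and the second of $b'(h)$ are $1$, and that the second entry of $r(g)$ and
the third of $s(g,h)$ are $-1$. We then argue as follows.
\begin{enumerate}
\item Since $r(g)$ kills $e_3$, it equals $(\tilde g,-1,0)$ for an operator
$\tilde g$ lifting $g$. As it kills $b(g,h)$, the second entry of $b(g,h)$ is
$\tilde g$. In particular, $\tilde0=0$ and $\tilde1=1$.
\item The row $s(0,1)$ kills $e_1$ and $b(1,1)$, so it is $(0,1,-1)$. Hence
$b(h,h)=(1,\tilde h,\tilde h)^{\mathsf T}$.
\item The row $s(h,0)$ kills $e_2$ and $b(h,h)$, so it is $(\tilde h,0,-1)$. Hence
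$b(g,h)=(1,\tilde g,\tilde h)^{\mathsf T}$.
\item The row $s(0,h)$ kills $e_1$ and $b(1,h)$, so it is $(0,\tilde h,-1)$. The
lift of $(1,0,0)$ kills $e_2$ and $e_3$, and has invertible first entry. Both rows
kill $b'(h)$, so $b'(h)=(0,1,\tilde h)^{\mathsf T}$.
\item The row $s(g,h)$ kills $b(0,g)$ and $b'(h)$, so it is
$(\tilde g,\tilde h,-1)$.
\end{enumerate}
If $g+hg'=h'$ in $\Lambda$, then $s(g,h)$ kills $b(g',h')$, so the lifted operators
satisfy the same relation. Thus $\widetilde M$ is a $\Lambda$-module.
\end{proof}

\begin{mysubsection}{A universal ring}\label{sring}
From now on, let $\Lambda$ be the ring generated by $a$, $a'$, $b$, $e$, $\phi$,
$\sigma$, $F_1,\dotsc,F_4$ and $t_0,\dotsc,t_4$, subject to the following relations.
The elements $a,a',b,e,t_0,\dotsc,t_4$ commute with each other, $\phi$ commutes with
$t_0,\dotsc,t_4$, and
$$
e^2=e,\quad\sigma a=a'\sigma,\quad\sigma b=b\sigma,\quad
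t_kF_k=F_kt_0\ \ (1\leq k\leq4),\quad t_1+t_2t_3=t_4.
$$

An \emph{elementary system} of size $n$ consists of four functions
$\nu_k:\ZZ/n\to\ZZ/n$, defining equations
\begin{equation}\label{eqelem}
u_{\nu_1(i)}+u_{\nu_2(i)}u_{\nu_3(i)}=u_{\nu_4(i)}\qquad(i\in\ZZ/n),
\end{equation}
together with a solution $\bar u\in\Fp^n$. The numbers of equations and unknowns
can always be made equal, by repeating equations or adding unused unknowns.

Given such a system, let $\Bbbk$ be the smallest finite field of characteristic $p$
with at least $n$ elements, and let $M$ be the space of functions
$\ZZ/n\to\Bbbk$. Let $a$ act by multiplication by an injective function, $b$ by a
constant which generates $\Bbbk$ over $\Fp$, and $e$ by the indicator function of
$0$. Let $\phi$ be the Frobenius of $\Bbbk$, let $\sigma$ be the cyclic shift, and
let $a'=\sigma a\sigma^{-1}$. Finally, let $F_k$ be precomposition with $\nu_k$, and
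let $t_0$ and $t_k$ be multiplication by $\bar u$ and $\bar u\circ\nu_k$. This makes
$M$ a $\Lambda$-module, of dimension $O(n\log n)$ over $\Fp$.
\end{mysubsection}

\begin{lemma}\label{lring}
$M$ lifts to $R$ if and only if $\bar u$ lifts to a solution of \eqref{eqelem} in
$R^n$.
\end{lemma}

\begin{proof}
Given a solution $u$, replace $\Bbbk$ by $R[b]/(f)$, where $f$ is a monic lift of
the minimal polynomial of $b$. Lift the function $a$, lift $\phi$ to any $R$-linear
endomorphism of $R[b]/(f)$, and define the other operators as before, using $u$.

Conversely, let $\widetilde M$ be a lift, and let $O\subseteq\End_R\widetilde M$ be
the commutative $R$-algebra generated by $a$ and $b$. Modulo $\mathfrak m$, these
two operators generate the algebra $\Bbbk^n$, over which $M$ is free of rank one.
By Nakayama's lemma $\widetilde M$ is a cyclic $O$-module, and since it is faithful
it is free of rank one. Hence $O/\mathfrak mO=\Bbbk^n$, and $O$ is its own
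centralizer. In particular $a'$, $e$ and the $t_k$ lie in $O$.

The operator $\sigma$ is invertible, and $\sigma O\sigma^{-1}\subseteq O$. The
conjugates of $e$ by powers of $\sigma$ thus give idempotents $e_i\in O$ lifting
the indicator functions of the points $i\in\ZZ/n$. They are orthogonal and have sum
$1$, because $\mathfrak mO$ contains no non-zero idempotent.

Now $b$ and the Frobenius generate $\End_{\Fp}\Bbbk$. By Nakayama's lemma, $e_ib$
and $e_i\phi e_i$ generate $\End_R(e_i\widetilde M)$. Each $t_k$ commutes with both,
so it acts on $e_i\widetilde M$ by a scalar $t_k(i)\in R$. The block
$e_iF_ke_{\nu_k(i)}$ is an isomorphism
$e_{\nu_k(i)}\widetilde M\to e_i\widetilde M$, so the relation $t_kF_k=F_kt_0$ gives
$t_k(i)=t_0(\nu_k(i))$. The last relation of $\Lambda$ now says that $u_i=t_0(i)$
solves \eqref{eqelem}.
\end{proof}

Let $d_0$ be the bound $5D$ of \S\ref{salg} for the pattern which Lemma
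\ref{lframe} associates to $\Lambda$. It does not depend on $p$.

\begin{thm}\label{tuniv}
For fixed $p$, any system $\mathcal E$ of polynomial equations over $\ZZ$ can be
converted in polynomial time into a finite simply connected unstable algebra
$K_{\mathcal E}$ of dimension $\leq d_0$, such that:
\begin{enumerate}
\item $K_{\mathcal E}$ is realizable if and only if $\mathcal E$ has a solution in
$\Zp$;
\item $K_{\mathcal E}$ is realizable by a finite complex, or equivalently by a
space of finite type, if and only if $\mathcal E$ has a solution in $\Zl$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $R$ be $\Zp$ or $\Zl$. Replace each unknown $\xi$ by $\xi/p$, clear
denominators, and multiply every equation by $p$. The zero vector solves the new
system modulo $p$, and it lifts to a solution in $R$ exactly when $\mathcal E$ is
solvable in $R$.

Add unknowns $z$ and $w$, with residues $0$ and $1$, and the equations $z+zz=z$ and
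$z+ww=w$. These force $z=0$ and $w=1$. Write each remaining equation as an equality
between polynomials with non-negative coefficients, build the coefficients from $w$
using their binary expansions, and introduce an unknown for each subexpression.
Sums, products and equalities are expressed by
$$
u+wu'=u'',\qquad z+uu'=u'',\qquad u+zz=u'.
$$
The residues of the new unknowns are determined by those of the old ones, so we
have an elementary system of polynomial size. Let $M$ be its module, and set
$K_{\mathcal E}=K_{\cC(M)}$. The result follows from Lemmas \ref{lring} and
\ref{lframe} and Proposition \ref{pconf}.
\end{proof}

\begin{mysubsection}{Proof of Theorem D}\label{sproofd}
(a) One reduction is Theorem \ref{tuniv}. For the other, by Theorem \ref{teq} we
need only express the condition $t\bmod p^2\in T$ by a system of equations of
polynomial size. An unknown $\delta$ with $\delta^2=\delta$ takes only the values
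$0$ and $1$ in $\Zp$. So the equations
$$
t_i=p^2t_i'+\sum_{k=0}^{p^2-1}k\,\delta_{ik},\qquad\sum_k\delta_{ik}=1,\qquad
\delta_{ik}^2=\delta_{ik}
$$
record the residue of $t$ in Boolean unknowns. The change of basis in
\S\ref{sres} is recorded by further Boolean unknowns. The polynomial-time
verification is then a Boolean circuit of polynomial size, each gate of which is a
polynomial equation.

(b) With $z$ and $w$ as above, encode the equations
$$
\xi_0=p,\qquad\xi_{i+1}=\xi_i^2\quad(0\leq i<s),\qquad\xi_s=0
$$
as an elementary system of size $O(s)$, in which each $\xi_i$ has residue $0$. Its
residue solution lifts to $\ZZ/p^{2^s}$, but not to $\Zp$. If $M$ is its module,
then $K_{\cC(M)}$ has rank $O(s\log s)$. By Lemmas \ref{lring} and \ref{lframe} and
Proposition \ref{pconf}, it has a realization of order $2^s-1$, but is not
realizable.

(c) Apply Theorem \ref{tuniv} to the equation $\xi^2=1-8p$. This has a solution in
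$\Zp$ by Hensel's lemma, and has none in $\QQ$.

(d) By the four squares theorem, every rational number has the form
$\xi_0/(1+\xi_1^2+\dotsb+\xi_4^2)$ with $\xi_i\in\ZZ$. This denominator never
vanishes on $\Zl$. Substituting such an expression for each unknown and clearing
denominators, we reduce solvability in $\QQ$ to solvability in $\Zl$. Now apply
Theorem \ref{tuniv}(b).\hfill$\Box$
\end{mysubsection}

\end{document}
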